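\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathscr D}
\newcommand{\U}{\mathscr U}
\newcommand{\V}{\mathscr V}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\lp}{\mathfrak l}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\vac}{|0\rangle}
\newcommand{\genj}{\langle J\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ve}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[An analytic form of Witten's conjecture]{An Analytic Form of Witten's Integrable Hierarchies Conjecture for $D_4$ and the Other Simple Singularities}
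\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fan-Jarvis-Ruan-Witten potential of a simple singularity is known to be a formal tau-function of a Kac-Wakimoto/Drinfeld-Sokolov hierarchy. We prove that its genus expansion is Borel summable when any finite set of descendant times is turned on, in all but an explicit finite set of directions. The sum is a tau-function of the same hierarchy and is entire in the lower times. The expansion is generically resurgent and diverges exactly like $(2g)!$. With infinitely many times, summability fails generically, even if the times decay faster than every exponential.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Witten conjectured that the total descendant potential of a simple singularity is a tau-function of an ADE integrable hierarchy. This was proved in type $A$ by Faber-Shadrin-Zvonkine \cite{FSZ} and in most other cases by Fan-Jarvis-Ruan \cite{FJR}. The last two cases, $(D_4,\genj)$ and $(D_4^T,G_{max})$, are the main theorem of Fan-Francis-Jarvis-Merrell-Ruan \cite{FFJMR}. Further symmetry groups are treated in \cite{FHS,Ba}, and Hirota equations for simple elliptic singularities are constructed in \cite{Mil}.

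In all of this work the potential
\[
\D=\exp\Phi,\qquad \Phi=\sum_{g\ge0}\hbar^{2g-2}\Phi_g(t),
\]
is a formal series in $\hbar$. Once descendants are present the series diverges, so the conjecture does not provide a function that solves the hierarchy. Our purpose is to show that the invariants do determine such functions, by Borel summation.

We say that a pair $(W,G)$ has \emph{type $\g$} if its potential is the Saito-Givental potential of the simple singularity with Lie algebra $\g$. The two pairs of \cite{FFJMR} have type $D_4$. Let $h$ be the Coxeter number, let $q_j$ be the dilaton-shifted times, indexed by exponents, and fix an integer $K>3h$ with $K\equiv1 \pmod h$. After setting $q_j=0$ for $j>K$, the $\Phi_g$ continue analytically to the variety $\U_K$ of non-degenerate solutions of the genus-zero string equation. Section~\ref{s:back} defines the \emph{regular} points $p\in\U_K$, an integer $\kappa(p)$, and a finite set $\Sigma(p)\subset\C$ of critical values computed in genus zero. All points near the origin are regular. So are all points with $q_K\neq0$, and for these $\kappa(p)=K$.

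\begin{thm}\label{thm:main}
Let $(W,G)$ be $(D_4,\genj)$, $(D_4^T,G_{max})$, or any other pair of type $\g$. Let $p\in\U_K$ be regular, and suppose that the ray $e^{i\theta}\R_{>0}$ misses $\Sigma(p)$.
\begin{enumerate}
\item At $p$, the series $\Phi$ and all its derivatives with respect to the times are Borel summable in the direction $\theta$. The sums exist on a common disc $\operatorname{Re}(e^{i\theta}/\hbar)>c$.
\item For each $\hbar$ in this disc, the exponential of the Taylor series formed from these sums is a tau-function of the Kac-Wakimoto/Drinfeld-Sokolov hierarchy of $\g$, and it satisfies the string equation. With the other times fixed, it converges to an entire function of the $q_j$ with $j<\kappa(p)$. Near $p$, this function is the exponential of the Borel sum of $\Phi$.
\item For $p$ in a dense Zariski open subset of $\U_K$, the series in (1) are resurgent.
\end{enumerate}
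\end{thm}

One might hope for convergence, or for summability on a whole neighborhood of the origin in the large phase space. Neither holds.

\begin{thm}\label{thm:sharp}
\
\begin{enumerate}
\item At almost every point of $\U_K$ we have $0<\limsup_g\,(|\Phi_g|/(2g)!)^{1/2g}<\infty$.
\item Let $\mathscr F$ be the Fr\'echet space of all $t$ such that $t_0=t_1=0$ and $\sum |q_j|z^j$ is entire. The set of $t\in\mathscr F$ at which $\Phi$ is Borel summable in some direction is meager.
\end{enumerate}
\end{thm}

To explain the difficulty, recall the best-known case. For $A_1$ with the time $t_2$, the string equation is Painlev\'e I. Scaling trades $\hbar$ for the independent variable, and summability follows from the theory of nonlinear equations at an irregular singular point \cite{Br,Co}. Riemann-Hilbert methods give analytic solutions with the Witten-Kontsevich asymptotics for the Painlev\'e I hierarchy \cite{BC}, and have been applied to the $(3,4)$ string equation \cite{Ha}. Upper bounds of order $(2g)!$ are known for topological recursion \cite{BEG}, but they do not give summability. For $D_4$ and general times there are three obstacles. The Stokes lines of the linear problem can cross. Its leading coefficient can fail to be regular, because of the exponent $3$. Finally, some of the critical values can vanish, which makes the nonlinear equation degenerate.

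We avoid the Stokes geometry altogether. The formal theorem is our input. With the string equation it gives a polynomial connection, as in \cite{Mo,KS,CW}. We show that every correlator is a polynomial in the finitely many coefficients of this connection. The dilaton equation then becomes a polynomial differential equation in $\hbar$ itself. Its linear part may be singular, but this matters only near the origin of the Borel plane, where a separate estimate applies. Its non-zero eigenvalues lie in $\Sigma(p)$, in agreement with the instanton actions predicted for minimal strings \cite{SS}. The entireness in part (2) is an analogue of Miwa's theorem \cite{Miw} on isomonodromic tau-functions.

We do not compute Stokes constants, and we do not claim that every point of $\Sigma(p)$ is an actual singularity of the Borel transform.

\section{Background and Notation}\label{s:back}

\subsection{The hierarchy}
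Put $\lp=\g((\lambda^{-1}))=\lp_+\oplus\lp_-$, where $\lp_+=\g[\lambda]$ and $\lp_-=\lambda^{-1}\g[[\lambda^{-1}]]$. Let $\rho$ be the half-sum of the positive coroots and let $z=\lambda^{1/h}$. We also regard $\lp$ as a subalgebra of $\g((z^{-1}))$, by $X\mapsto z^{\ad\rho}X$. \emph{Degree} always means degree in $z$. The elements of $\lp_-$ have negative degree, and all homogeneous components of elements of $\lp_+$ have degree greater than $-h$. Differentiation by $\lambda$ in $\g((z^{-1}))$ induces on $\lp$ the derivation
\[
\partial=\partial_\lambda+\ad\rho/(h\lambda).
\]

The principal Heisenberg subalgebra is $\s=\lp\cap\h((z^{-1}))$, for a suitable Cartan subalgebra $\h$. Roots $\alpha$ will be roots of $\h$. The algebra $\s$ has a basis $\Lambda_{\pm j}$ of degrees $\pm j$, with $\Lambda_{j+h}=\lambda\Lambda_j$. Here $j$ runs over the positive exponents of the affine algebra, counted with multiplicity. No exponent is divisible by $h$, and $\Lambda_1$ is regular.

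The completed basic representation of the affine algebra is $\C[[s_j]]$, with vacuum $\vac=1$. On it $\Lambda_j$ acts by $\partial/\partial s_j$ and $\Lambda_{-j}$ by $js_j$. The vacuum is killed by $\lp_+$, and $X\mapsto X\vac$ is injective on $\lp_-$.

The Kac-Wakimoto hierarchy \cite{KW} says that the Casimir tensor kills $\tau\otimes\tau$. Over any $\C$-algebra, its solutions with constant term $1$ are exactly the vectors
\begin{equation}\label{eq:orbit}
\tau=\gamma\vac,\qquad\gamma\in\exp\lp_- .
\end{equation}
Indeed, contracting the Casimir equation with $\langle0|$ in one factor shows that the lowest non-constant term of $\tau$, for the grading by powers of $\lambda$, lies in $\lp_-\vac$. One removes this term and repeats. This also shows that the coordinates of $\gamma$ are polynomials in the coefficients of $\tau$.

\subsection{The potential}
Let $t_k=(t_k^a)$ be the descendant times, with $a=1$ for the identity. Put $x=t_0^1$, denote $\partial/\partial x$ by a prime, and set $w_a=\hbar^2\partial\Phi'/\partial t_0^a$. The following facts are known for every pair of type $\g$.

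\begin{thm}[{\cite{GM,FGM,Wu}}]\label{thm:formal}
There are coordinates $q_j$, which are non-zero constant multiples of the $t_k^a-\delta_{k1}\delta_{a1}$ in a suitable homogeneous basis, with the properties below. The index is $j=m_a+kh$, where $m_a$ is the $a$th exponent of $\g$.
\begin{enumerate}
\item In the variables $q_j/\hbar$, the potential $\D$ solves the Kac-Wakimoto hierarchy.
\item The string equation reads $L\D=0$, where $L$ is quadratic in the $\Lambda_{\pm j}$ and $[L,X]=\partial X$ modulo scalars for $X\in\lp$.
\item Each $\hbar^2\partial^2\Phi/\partial q_i\partial q_j$ is a polynomial in $w,\hbar w',\hbar^2w'',\dots$ without constant term.
\end{enumerate}
\end{thm}

Write $\partial_j=\partial/\partial q_j$. The dilaton equation \cite{FJR} is
\begin{equation}\label{eq:dil}
\Big(\hbar\partial_\hbar+\sum q_j\partial_j\Big)\Phi=-\tfrac1{24}\operatorname{rank}\g .
\end{equation}
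By the \emph{correlators} we mean the power series $\hbar^2\partial_j\Phi$ and $\hbar^n\partial_{j_1}\cdots\partial_{j_n}\Phi$ for $n\ge2$. The indices are arbitrary, but after differentiating we set $q_j=0$ for $j>K$. By Theorem~\ref{thm:formal}(3), the correlators with $n\geq2$ are polynomials in the $\hbar^kw^{(k)}$.

Differentiating the string equation by $t_0$ therefore gives a polynomial system
\begin{equation}\label{eq:string}
\mathscr E(w,\hbar w',\dots,\hbar^mw^{(m)};t_{\ge1})=t_0 .
\end{equation}
Let $\U_K$ be the set of $(v,t_{\ge1})$ at which $\partial_v\mathscr E(v,0,\dots,0;t_{\ge1})$ is invertible. It is Zariski open in an affine space and contains the origin. Setting $t_0=\mathscr E(v,0,\dots,0;t_{\ge1})$ makes the $q_j$, $j\le K$, into \'etale coordinates on $\U_K$. Define elements of $\s$ by
\[
\xi=\sum_{j\le K}q_j\Lambda_j,\qquad P=\sum_j\hbar^2(\partial_j\Phi)\,\Lambda_{-j}/j,\qquad\eta=\xi-P .
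\]
A subscript $0$ on a series in $\hbar$ denotes its value at $\hbar=0$.

\begin{df}
A point $p\in\U_K$ is \emph{regular} if the polynomial $\alpha(\xi)\in\C[z]$ is non-zero for every root $\alpha$. In that case let $k_\alpha\geq1$ be its degree, and let $\kappa(p)=\min k_\alpha$. We shall see that the series $\alpha(\eta_0)$ are algebraic functions of $\lambda$. The set $\Sigma(p)$ consists of the values $\phi(\lambda_0)$, where $\phi$ is a branch of one of them and $d\phi/d\lambda$ vanishes at $\lambda_0\in\C$.
\end{df}

A point is regular as soon as $q_j\ne0$ for some $j\equiv1\pmod h$. The dilaton shift gives $q_{h+1}\ne0$ near the origin.

\begin{rem}\label{rem:zero}
If $v=0$, then $t_0=0$ and all correlators vanish at $\hbar=0$, by Theorem~\ref{thm:formal}(3) and \eqref{eq:dil}. Thus $\eta_0=\xi$. In type $D_4$ we can write $\xi=(f(z),f(\omega z),f(\omega^2z),f_*(z^3))$, where $\omega=e^{2\pi i/3}$ and $f,f_*$ are odd polynomials whose coefficients are linear in the $q_j$. The non-zero elements of $\Sigma(p)$ are then the non-zero critical values of $f(z)\pm f(\omega z)$ and $f(z)\pm f_*(z^3)$.
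\end{rem}

\subsection{Borel sums}
A series $f=\sum f_n\hbar^n$ is \emph{Gevrey} if $|f_n|\le C^{n+1}n!$. Its Borel transform $\hat f=\sum_{n\ge1}f_n\zeta^{n-1}/(n-1)!$ then converges near $0$. The series is \emph{Borel summable} in the direction $\theta$ if $\hat f$ continues to an open sector around $e^{i\theta}\R_{>0}$, with a bound $Ce^{c|\zeta|}$. Its sum is
\[
f_0+\int_0^{e^{i\theta}\infty}e^{-\zeta/\hbar}\hat f(\zeta)\,d\zeta,\qquad\operatorname{Re}(e^{i\theta}/\hbar)>c .
\]
For $\Phi$, the terms of genus $0$ and $1$ are added unchanged. Products of series without constant term correspond to convolutions. Hence summation is a ring homomorphism, and polynomials in summable series have sums on the same disc. A series is \emph{resurgent} if $\hat f$ is endlessly continuable in the sense of \cite{KSa}. Resurgent series also form a ring \cite{KSa}.

\section{Shared Properties of the Correlators and Potentials}

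The results of this section hold for all types at once. We begin with a bound that uses the Nagumo norms, as in \cite{CRSS}. The symbol $\ll$ denotes coefficientwise inequality.

\begin{lm}\label{lm:gevrey}
The correlators and $\sum_{g\ge2}\hbar^{2g-2}\Phi_g$ have coefficients that are regular functions on $\U_K$. They are Gevrey, locally uniformly on $\U_K$.
\end{lm}

\begin{proof}
Equation \eqref{eq:string} determines the coefficients of $w=v+O(\hbar)$ recursively, as regular functions on $\U_K$. On a small polydisc around any point, the implicit function theorem puts it in the form
\[
w=v(t)+\Xi(t;\hbar w',\dots,\hbar^mw^{(m)}),\qquad\Xi(t;0)=0,
\]
with $v$ and $\Xi$ bounded and holomorphic. Let $d(x)$ be the distance to the boundary of the $x$-disc, and put $\|f\|_n=\sup|f|d(x)^n$. Cauchy's inequality gives $\|f'\|_{n+1}\le e(n+1)\|f\|_n$. For $f=\sum f_n\hbar^n$ set $[f]=\sum\|f_n\|_n\ve^n/n!$. Then $[f\tilde f]\ll[f][\tilde f]$ and $[\hbar f']\ll e\ve[f]$. So
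\[
[w]\ll C+\Xi^+\big(e\ve[w],\dots,(e\ve)^m[w]\big)
\]
for a convergent majorant $\Xi^+$ of $\Xi$. By induction on the order, $[w]$ is dominated by the solution of the corresponding equality, which converges.

This proves the claim for all polynomials in the $\hbar^kw^{(k)}$. The remaining cases follow from \eqref{eq:dil}, which gives $(1-2g)\partial_j\Phi_g=\sum q_i\partial_i\partial_j\Phi_g$, and $(2-2g)\Phi_g=\sum q_i\partial_i\Phi_g$ for $g\ne1$.
\end{proof}

Since $\U_K$ is irreducible, identities among correlators that hold formally at the origin hold on all of $\U_K$. The hierarchy is invariant under translations and under multiplication by exponentials of affine functions. Hence
\[
\tau(s)=e^{-P/\hbar}\,\frac{\D(q+\hbar s)}{\D(q)}=\exp\sum_{n\ge2}\frac{\hbar^n}{n!}\sum\partial_{j_1}\cdots\partial_{j_n}\Phi\;s_{j_1}\cdots s_{j_n}
\]
is a solution. Write $\tau=\gamma\vac$ as in \eqref{eq:orbit}. Note that $\tau$ has no linear term and that $\tau_0$ is the exponential of a quadratic form.

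\begin{prop}\label{prop:lax}
Put $\chi=\xi-\sum q_j\partial_jP$, and define $A,B\in\lp$ by
\begin{equation}\label{eq:AB}
\gamma^{-1}(\hbar\partial-\partial\eta)\gamma=\hbar\partial_\lambda-A,\qquad
\gamma^{-1}(\hbar^2\partial_\hbar+\chi)\gamma=\hbar^2\partial_\hbar+B .
\end{equation}
Then $A$ and $B$ lie in $\lp_+$, the degree of $A$ is at most $K-h$, and
\begin{equation}\label{eq:ode}
\hbar^2\partial_\hbar A=[A,B]+\hbar(A-\partial_\lambda B).
\end{equation}
\end{prop}

\begin{proof}
Translating the string equation and conjugating by $e^{P/\hbar}$ gives $(\hbar L-\partial\eta+c)\tau=0$ for a scalar $c$. Up to a scalar, $L-\rho/(h\lambda)$ is the Sugawara operator that acts as $\partial_\lambda$, and this operator kills $\vac$. Conjugating by $\gamma$, we find that $A\vac$ is a multiple of $\vac$. Thus $A\in\lp_+$. The degree bound is clear from \eqref{eq:AB}.

The definition of $\tau$ gives $\hbar\partial_j\tau=(\Lambda_j-\partial_jP)\tau$. By \eqref{eq:dil}, the operator $\hbar\partial_\hbar+\sum q_j\partial_j$ kills $\tau$ and fixes $P$. The first fact gives $(\hbar^2\partial_\hbar+\chi)\tau=0$, so $B\in\lp_+$. The second gives $\chi=\eta-\hbar\partial_\hbar\eta$, so $\hbar^2\partial_\hbar+\chi$ commutes with $\partial-\hbar^{-1}\partial\eta$. Conjugating this relation by $\gamma$ yields \eqref{eq:ode}.
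\end{proof}

Since $\gamma^{-1}\partial_\hbar\gamma\in\lp_-$, the element $B$ is the $\lp_+$-part of $\gamma^{-1}\chi\gamma$. At $\hbar=0$ we have
\[
A_0=\gamma_0^{-1}(\partial\eta_0)\gamma_0,\qquad B_0=\gamma_0^{-1}\eta_0\gamma_0 .
\]
So $\alpha(\eta_0)$ and its derivative are eigenvalues of the commuting polynomial matrices $\ad B_0$ and $\ad A_0$. They are therefore algebraic, and $\Sigma(p)=-\Sigma(p)$ is finite for regular $p$.

From now on $p$ is regular. Let $\V\subset\U_K$ be the locus where all the $k_\alpha$ have the same values as at $p$. It is smooth, it is locally stable under changes of the $q_j$ with $j<\kappa(p)$, and it equals $\{q_K\ne0\}$ if $q_K(p)\ne0$. The following reconstruction lemma closes the system \eqref{eq:ode}.

\begin{lm}\label{lm:rec}
On $\V$, every correlator, and hence every coordinate of $\gamma$ and $B$, is a polynomial in $\hbar$ and the coordinates of $A$. The coefficients of these polynomials are regular on $\V$.
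\end{lm}

\begin{proof}
Let $\xi_k$ be the part of $\xi$ of degree $k$. Let $\mathfrak m_k$ be the sum of the root spaces with $k_\alpha=k$, and let $\mathfrak m_0=\h$. Then $\g_k=\mathfrak m_0\oplus\dots\oplus\mathfrak m_k$ is the centralizer of the $\xi_j$ with $j>k$. The $\mathfrak m_k$ are stable under the Coxeter automorphism, so they induce a graded decomposition of $\lp$. Hence there is a unique factorization
\[
\gamma=e^{U_0}e^{U_1}\cdots e^{U_K},\qquad U_k\in\lp\cap z^{-1}\mathfrak m_k[[z^{-1}]].
\]
Let $\nabla_k=(e^{U_0}\cdots e^{U_k})^{-1}(\hbar\partial-\partial\eta)\,e^{U_0}\cdots e^{U_k}$. Then
\[
\nabla_k=\hbar\partial-\sum_{j\ge k}\partial\xi_j-a_k,
\]
where $a_k$ has values in $\g_k$ and degree less than $k-h$. We know $\nabla_K=\hbar\partial_\lambda-A$.

Suppose that $\nabla_k$ is known, with $k\ge1$. The operator $\nabla_{k-1}=e^{\ad U_k}\nabla_k$ has no $\mathfrak m_k$-component, and $U_k$ commutes with $\xi_j$ for $j>k$. Thus
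\begin{equation}\label{eq:stage}
\pr_{\mathfrak m_k}e^{\ad U_k}(\hbar\partial-\partial\xi_k-a_k)=0 .
\end{equation}
In degree $k-h-n$, the component of $U_k$ of degree $-n$ enters only through its bracket with $\partial\xi_k$. All other terms involve only $\hbar$, $a_k$ and earlier components of $U_k$, because $\partial$ has degree $-h<k-h$. Since $\ad\partial\xi_k$ is invertible on $\mathfrak m_k((z^{-1}))$, we recover $U_k$ and $\nabla_{k-1}$ polynomially.

Finally, $e^{U_0}$ acts as the exponential of a linear form in $s$. As $\tau$ has no linear term, $U_0$ is minus the linear term of $e^{U_1}\cdots e^{U_K}\vac$. This determines $\tau$. The identity $\nabla_0=\hbar\partial-\partial(\xi-P-\hbar U_0)$ then determines $P$.
\end{proof}

Substitute these polynomials into \eqref{eq:ode} and discard the components of degree greater than $K-h$. We obtain a finite polynomial system
\begin{equation}\label{eq:F}
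\hbar^2\partial_\hbar A=F(\hbar,A).
\end{equation}
Its solution $A$ is Gevrey by Lemma~\ref{lm:gevrey}. Let $M$ be the linear part $d_AF$ at $(0,A_0)$ and at the point $p$.

Let $\mathscr I$ be the ideal of polynomials $f(\hbar,A)$, with coefficients regular on $\V$, that vanish on our formal solution. Let $T$ be the common kernel of their differentials $d_Af$ at the same point. If $f\in\mathscr I$, then $\hbar^2\partial_\hbar f+d_Af\cdot F\in\mathscr I$, and the differential of the latter is $d_Af\circ M$. Hence $M(T)\subset T$. We may add elements of $\mathscr I$ to the components of $F$ without losing the solution.

\begin{prop}\label{prop:eig}
\
\begin{enumerate}
\item One can choose $F$ so that every eigenvalue of its linear part at $p$ lies in $\Sigma(p)\cup\{0\}$.
\item On $\V=\{q_K\ne0\}$, one can choose $F$ so that its linear part is invertible on a dense Zariski open set.
\end{enumerate}
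\end{prop}

\begin{proof}
A vector $\delta A\in T$ induces variations $\delta\gamma$, $\delta P$ and $\delta B\in\lp_+$ through Lemma~\ref{lm:rec}. They satisfy the linearization at $\hbar=0$ of every polynomial identity above. Put $X=\gamma_0^{-1}\delta\gamma\in\lp_-$ and $\z=\gamma_0^{-1}\s\gamma_0$. Then
\[
\delta A=[A_0,X]+Z,\qquad M\delta A=[\delta A,B_0]+[A_0,\delta B],
\]
where $Z=-\gamma_0^{-1}(\partial\,\delta P)\gamma_0\in\z$. Moreover $\delta\tau=\gamma_0X\vac$ has no constant or linear term. We have $\lp=\z\oplus\z^\perp$. Both $\ad A_0$ and $\ad B_0$ kill $\z$ and preserve $\z^\perp$, and $\ad A_0$ is invertible on $\z^\perp$ because $p$ is regular.

(1) Adding elements of $\mathscr I$, we can make the linear part vanish on a complement of $T$. It remains to examine $M$ on $T$. Suppose that $M\delta A=a\,\delta A$ with $a\notin\Sigma(p)\cup\{0\}$. Projection to $\z$ gives $Z=0$. The eigenvalue equation becomes $[A_0,(a+\ad B_0)X-\delta B]=0$. So
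\[
(\ad A_0)X\in\lp_+,\qquad(a+\ad B_0)X\in\lp_++\z .
\]
The $\C[\lambda]$-module $\mathscr N=(\lp_++\z)/\z$ is free of finite rank. The joint eigenvalues of $\ad A_0$ and $\ad B_0$ on it are the pairs $(\partial\alpha(\eta_0),\alpha(\eta_0))$. By assumption, $(0,-a)$ is not a joint eigenvalue on any fiber. By Nakayama's lemma, $\ad A_0$ and $a+\ad B_0$ generate the unit ideal of $\C[\lambda][\ad A_0,\ad B_0]\subset\operatorname{End}\mathscr N$. Since $\mathscr N$ spans $\lp/\z$ over $\C((\lambda^{-1}))$, it follows that $X\in\lp_++\z$.

Therefore $\delta\tau=(S+c)\tau_0$ for some $S\in\s$ and some scalar $c$. This is an affine function times $\tau_0$. It has no constant or linear term, so it vanishes. Thus $X=0$ and $\delta A=0$.

(2) Write $K=kh+1$, and take for $p$ the point with $v=0$ and $\xi=(\lambda+\lambda^k)\Lambda_1$. It lies in $\U_K$, since the Jacobian of \eqref{eq:string} there is a non-zero multiple of its value at the origin. By Remark~\ref{rem:zero}, $\gamma_0=1$ and
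\[
B_0=(\lambda+\lambda^k)\Lambda_1,\qquad A_0=h^{-1}(h+1+K\lambda^{k-1})\Lambda_1 .
\]
The two scalar factors are coprime.

Let $\delta A\in T$ satisfy $M\delta A=0$. As before, $[A_0,X]$ and $[B_0,X]$ lie in $\lp_++\s$. Hence so does $[\Lambda_1,X]$, which means that $\partial(\delta\tau)/\partial s_1$ is an affine function of $s$. Since $\tau_0=1$, the variations of the $\hbar^nw^{(n)}$ vanish for $n\ge1$. By \eqref{eq:string}, $\delta w=0$ as well. So $\delta\tau=0$ and $X=0$. Now $\delta A=Z$ lies in $\lp_+$ and has degree less than $-h$, so it is zero.

Thus $\ker M\cap T=0$. Choose $f_i\in\mathscr I$ whose differentials are coordinates on $\ker M$, and a basis $c_i$ of a complement of the image of $M$. The linear part of $F+\sum c_if_i$ is invertible at $p$. Its determinant is a regular function on the irreducible variety $\V$, which proves (2).
\end{proof}

\section{Proof of the Main Theorem}

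Two analytic facts are still needed. They are Lemmas~\ref{lm:borel} and~\ref{lm:entire}, which we prove after deducing the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Choose $F$ as in Proposition~\ref{prop:eig}(1). By Lemma~\ref{lm:borel}, $A$ is summable in the direction $\theta$, uniformly near $p$ in $\V$. By Lemma~\ref{lm:rec}, so are all correlators, and their sums exist on the same disc. By \eqref{eq:dil}, the same holds for $\hbar\partial_\hbar\Phi$. The inverse of $\hbar\partial_\hbar$ acts on Borel transforms by $\zeta^{-1}\int_0^\zeta$, so $\Phi$ is summable too.

(2) Each coefficient of the identity $\tau=\gamma\vac$, of the string equation, and of the first identity in \eqref{eq:AB} is a polynomial relation among $\hbar$ and finitely many correlators. These relations pass to the sums. Hence the sum of $\tau$ is a tau-function. Its product with the sum of $\D(q)e^{P/\hbar}$, formed by summing the exponent, is the series in the statement. This product is a tau-function and satisfies the string equation. It is entire in the $s_j$ with $j<\kappa(p)$ by Lemma~\ref{lm:entire}. Summation is uniform in the corresponding $q_j$, so it commutes with differentiation by them. The Borel sum of $\Phi$ is therefore holomorphic in these times near $p$, and has the required Taylor series.

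(3) Kamimoto \cite{Ka} proved the following. If $F(\hbar,Y)$ is holomorphic near the origin, $F(0,0)=0$, and $d_YF(0,0)$ is invertible, then the formal solution $Y=O(\hbar)$ of $\hbar^2\partial_\hbar Y=F$ is resurgent. By Proposition~\ref{prop:eig}(2), this applies to $A-A_0$ at generic $p$. Resurgence is preserved by sums, products and $\zeta^{-1}\int_0^\zeta$, so it passes to the correlators and to $\Phi$.
\end{proof}

The first lemma uses the convolution method of \cite{Br}. The Gevrey bound takes the place of the usual assumption that the linear part is invertible.

\begin{lm}\label{lm:borel}
Let $Y$ be a Gevrey solution of a polynomial system $\hbar^2\partial_\hbar Y=F(\hbar,Y)$. If $M=d_YF(0,Y_0)$ has no eigenvalue on $e^{i\theta}\R_{>0}$, then $Y$ is Borel summable in the direction $\theta$. If the data depend holomorphically on parameters and the Gevrey bound is uniform, then summability is uniform and the sum is holomorphic for nearby parameters.
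\end{lm}

\begin{proof}
Let $Z(\zeta)$ be the vector of Borel transforms of all monomials in $\hbar$ and $Y-Y_0$ of degrees from $1$ to $\max(2,\deg F)$. It is holomorphic and bounded on some disc $|\zeta|\le3r$. The transform of $\hbar$ is $1$, and that of $\hbar^2\partial_\hbar Y$ is $\zeta\hat Y$. The transform of each monomial of degree at least two is the convolution of two components of $Z$. Since $F(0,Y_0)=0$, the vector $(\zeta-M)\hat Y$ is a constant plus a linear combination of such convolutions.

Let $S$ be the $\delta$-neighborhood of the ray, with $\delta<r$ so small that $(\zeta-M)^{-1}$ is bounded on $S\cap\{|\zeta|\ge r\}$. On that set the equations take the form
\begin{equation}\label{eq:conv}
Z=a(\zeta)+\sum_{i,j}b_{ij}(\zeta)\,Z_i*Z_j,
\end{equation}
with $a$ and $b_{ij}$ bounded and holomorphic.

Let $S_R$ be the $\delta$-neighborhood of the segment $[0,Re^{i\theta}]$. It is convex. Suppose that $Z$ has been continued to $S_R$, as is the case for $R=2r$. Take $\zeta_0$ on the ray with $R\le|\zeta_0|\le R+\delta/2$. For $\zeta=\zeta_0+y$ we have
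\[
(Z_i*Z_j)(\zeta)=\int_0^y\big(Z_i(u)Z_j(\zeta-u)+Z_j(u)Z_i(\zeta-u)\big)\,du+\int_y^{\zeta_0}Z_i(u)Z_j(\zeta-u)\,du .
\]
For $|y|<\delta$, the last integral involves only values of $Z$ in $S_R$. So \eqref{eq:conv} is a linear Volterra system for $y\mapsto Z(\zeta_0+y)$, with holomorphic coefficients on $|y|<\delta$. It has a unique holomorphic solution on that disc, which agrees with $Z$ near $y=0$. This continues $Z$ to $S_{R+\delta/2}$, and by induction to $S$.

Halve $\delta$, and let $m(u)$ be the supremum of $|Z|$ on $S\cap\{|\zeta|=u\}$. It is locally bounded. By \eqref{eq:conv} and the bound on the disc, $m\le C+C\,m*m$. Fix $c>4C^2$. The continuous function $I(R)=\int_0^Re^{-cu}m(u)\,du$ satisfies $I(0)=0$ and $I\le C/c+CI^2$. It cannot take the value $2C/c$, so $I<2C/c$. Hence $n(R)=\sup_{u\le R}e^{-cu}m(u)$ satisfies $n\le C+CIn\le C+n/2$. We conclude that $|Z|\le2Ce^{c|\zeta|}$ on $S$.

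The same $r,\delta,C$ work for nearby directions and nearby parameters, and the solutions of the Volterra systems depend holomorphically on the parameters. This gives the bound in a sector, and the last assertion.
\end{proof}

\begin{lm}\label{lm:entire}
Let $\xi$ come from a regular point, and put $\kappa=\min k_\alpha$. Let $\hbar\in\C^*$. Suppose that $P\in\s$, of negative degree, and $\gamma\in\exp\lp_-$ have complex coefficients and satisfy the first identity in \eqref{eq:AB} with $A\in\lp_+$. Then the restriction of $\gamma\vac$ to the variables $s_j$, $j<\kappa$, is entire.
\end{lm}

\begin{proof}
We may assume $\kappa>1$. We first bound the coefficients of $\gamma$, then show that a power of $\gamma\vac$ is entire, and finally extract the root.

For $U=\sum U^{(n)}z^{-n}$ put $[U]=\sum\|U^{(n)}\|\ve^n/(n!)^{1/\kappa}$, using a matrix norm in the adjoint representation. This is submultiplicative, and its convergence is unaffected by multiplying $U$ by a power of $z$. For $k\ge\kappa$ we have $[z^{h-k}\partial U]\ll\ve^k[U]$, because $(n+k)!\ge n^\kappa n!$.

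Factor $\gamma$ as in Lemma~\ref{lm:rec}. Then $U_k=0$ for $0<k<\kappa$. For $k\ge\kappa$, multiply \eqref{eq:stage} by $z^{h-k}$ and put $\beta=[z^{h-k}a_k]$, a series without constant term. We get
\[
[U_k]\ll C\big(\beta+\ve^k[U_k]+[U_k]^2\big)e^{C[U_k]} .
\]
By the method of majorants, if $\beta$ converges then so does $[U_k]$, and so does the series $\beta$ of the next stage. For $k=K$ the series $\beta$ is a polynomial. Hence $[U_k]$ converges for all $k\ge1$.

We may drop $e^{U_0}$, since it contributes only the exponential of a linear form. Multiplying $e^{U_1}\cdots e^{U_K}$ on the right by a constant unipotent element, which fixes $\vac$, returns us to $\exp\lp_-$. So we may assume that the coefficients of $\lambda^{-n}$ in $\gamma^{\pm1}$ and $\log\gamma$ are bounded by $C^n(n!)^{h/\kappa}$.

Let $\Gamma=\exp\sum_{j<\kappa}s_j\Lambda_j$, so that the series in question is $f(s)=\langle0|\Gamma\gamma\vac$. In the adjoint representation, $\Gamma^{\pm1}$ is entire in $\lambda$ and is $O(\exp(C|\lambda|^{(\kappa-1)/h}))$. Its coefficient of $\lambda^n$ is therefore bounded by $C^{n+1}(n!)^{-h/(\kappa-1)}$, locally uniformly in $s$.

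Vacuum expectations depend only on the level. The semi-infinite wedge of $\lp$ has level $2h$, as does the $2h$th tensor power of the basic representation. The determinant formula for the wedge \cite{SW} thus gives an identity of formal series
\[
f^{2h}=\det(1+ba),\qquad a=\pr_-\gamma\pr_+\gamma^{-1}\colon\lp_+\to\lp_-,\qquad b=\Gamma^{-1}\pr_+\Gamma\colon\lp_-\to\lp_+ ,
\]
where $\pr_\pm$ are the projections to $\lp_\pm$; compare \cite{CW}. The blocks of $a$ and $b$ between $\lambda^l\g$ and $\lambda^{-k}\g$ are bounded, respectively, by
\[
C^{k+l}(k!\,l!)^{h/\kappa}\qquad\text{and}\qquad C^{k+l}(k!\,l!)^{-h/(\kappa-1)} .
\]
Choose $h/\kappa<\nu<h/(\kappa-1)$. Divide the blocks of $a$ by $(k!\,l!)^\nu$ and multiply those of $b$ by the same number. This does not change the determinant, and it makes both operators Hilbert-Schmidt, locally uniformly in $s$. Hence $f^{2h}$ is entire and bounded by $\exp(\|a\|_2\|b\|_2)$.

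Let $X_n$ be the truncation of $\log\gamma$ at $\lambda^{-n}$, and let $f_n=\langle0|\Gamma e^{X_n}\vac$. The estimates above hold for $e^{X_n}$ with constants independent of $n$. In the unitary structure of the basic representation, a Laurent polynomial loop $X$ satisfies $\|X^m\vac\|\le C^m\sqrt{m!}$, by the energy bounds of \cite{GW}. Applying this to $X_n$ and to the adjoint of $\log\Gamma$ shows that $f_n$ is entire. The $f_n$ are locally uniformly bounded, because the $f_n^{2h}$ are. Each Taylor coefficient of $f_n$ equals that of $f$ for large $n$. By Montel's theorem, $f$ is entire.
\end{proof}

\section{Sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
By Lemma~\ref{lm:gevrey}, the plurisubharmonic functions $u_g=\frac1{2g}\log(|\Phi_g|/(2g)!)$ are locally uniformly bounded above on the connected set $\U_K$. By \cite[Thm 4.1.9]{Ho}, either they tend to $-\infty$ uniformly on compact sets, or a subsequence converges in $L^1_{loc}$. The second alternative gives the result, so we exclude the first.

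Fix a semisimple point $v$. Givental's formula \cite{Gi} writes $\Phi_g$, $g\ge2$, as a sum over connected stable graphs whose vertices are labeled by idempotents. The edge weights depend only on $v$. A vertex labeled $i$ contributes a power of a constant $\Delta_i\ne0$ times a derivative of the Witten-Kontsevich potential at times $(0,T_1^i,T_2^i,\dots)$, which are affine functions of $t_{\ge1}$. If $t_k=0$ for $k\ge3$, then $(t_1,t_2)\mapsto(T_1,T_2)$ is a bijection, and $\U_K$ is given by $T_1^i\ne1$ for all $i$.

Take $T_1=(1-\ve,0,\dots,0)$ and $T_2=(1,0,\dots,0)$. By the dilaton equation and the dimension constraint, a vertex of genus $g'$ and valence $n$ contributes a Laurent polynomial in $\ve$ with a pole of order at most $5(g'-1)+2n$. A graph with $E$ edges thus has a pole of order at most $5(g-1)-E$. So the coefficient of $\ve^{5-5g}$ in $\Phi_g$ is
\[
\Delta_1^{g-1}\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}=\frac{\Delta_1^{g-1}\,2^g\,b_g}{(5g-5)(5g-3)} .
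\]
Here, by \cite{IZ}, $b_1=\frac1{24}$ and $b_{g+1}=\frac{25g^2-1}{24}b_g+\frac12\sum_{m=1}^gb_mb_{g+1-m}$. In particular $b_{g+1}\ge g^2b_g$. Cauchy's inequality now gives $\max_{|\ve|=1}|\Phi_g|\ge c^g(2g)!$ for some $c>0$, as required.
\end{proof}

For the second part we show that a convergent $P$ would contradict the absence of monodromy.

\begin{lm}\label{lm:div}
In the situation of Theorem~\ref{thm:main}, fix $\hbar$ and replace each coefficient of $P$ by its Borel sum. The resulting series in $z^{-1}$ diverges.
\end{lm}

\begin{proof}
We use the same letters for the sums. By \eqref{eq:AB},
\[
\gamma A\gamma^{-1}=\partial\eta-\hbar\rho/(h\lambda)-\hbar(\partial_\lambda\gamma)\gamma^{-1}.
\]
The second term on the right is orthogonal to $\s$ for reasons of degree. So is the third. Indeed, its residue pairing with $\Lambda_{\pm j}$ is a multiple of the central term of $\gamma^{-1}\Lambda_{\pm j}\gamma$. That term is $\langle0|\Lambda_{\pm j}\gamma\vac$, which vanishes because $\tau$ has no linear term.

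Choose a constant $H\in\h\subset\g((z^{-1}))$ such that $f=(H,\partial\eta)$ is non-zero. Then $f=(R,A)$, where $R=\gamma^{-1}H\gamma$ is killed by $D=\hbar\partial_\lambda-\ad A$. The first $\C(\lambda)$-linear relation among $A,DA,D^2A,\dots$ gives a scalar differential equation for $f$. By minimality, every local analytic solution of this equation has the form $(\tilde R,A)$ with $D\tilde R=0$. It is therefore entire in $\lambda$, since $A$ is a polynomial. If $P$ converged, $f$ would be such a solution. But $f$ is non-zero and contains only non-integral powers of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
On $\mathscr F$, each $\Phi_g$ is a polynomial in finitely many times, and $\Phi_0=\Phi_1=0$, by the dimension constraint. For rational $\theta$ and $n\ge1$, let $C_{\theta,n}$ be the set of $t$ such that $\hat\Phi$ is holomorphic and bounded by $ne^{n|\zeta|}$ on $\{|\zeta|<1/n\}\cup\{|\arg\zeta-\theta|<1/n\}$. These sets are closed by Montel's theorem, and every summable point lies in one of them. It suffices to show that they have empty interior.

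Otherwise some $C_{\theta,n}$ has an interior point with finitely many non-zero times. With $v=0$, this is a regular point $p$ of some $\U_K$. There is an $R$ such that, for each $j>2h$, changing $q_j$ by at most $R^{-j}$ keeps us in $C_{\theta,n}$. On this disc $\hat\Phi$ is holomorphic in $q_j$, because its Taylor coefficients are and the bound is uniform. Cauchy's inequality bounds the Borel transform of $\partial_j\Phi$ at $p$ by $nR^je^{n|\zeta|}$.

Choose a direction in the sector that misses $\Sigma(p)$, and a small $\hbar$ in that direction. The Borel sums of the $\partial_j\Phi$ are then $O(R^j)$. So the sum of $P$ converges for large $z$, contrary to Lemma~\ref{lm:div}.
\end{proof}

\end{document}
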